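\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pos}{\mathrm{Pos}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Up}{U^{>0}}
\newcommand{\Vp}{V^{>0}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
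\renewcommand{\epsilon}{\varepsilon}

\title{Parametrizing positive representations along geodesic laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We parametrize the $\Theta$--positive representations of the fundamental group of a closed surface, for every simple adjoint group $G$ with a positive structure and along every maximal geodesic lamination. The parameters are a positive triple of flags for each complementary triangle, and a flat bundle which plays the r\^ole of the shear coordinates. They are subject to one equation and finitely many inequalities. When $G$ is split they identify the Hitchin component with a convex polyhedral cone, which extends the Bonahon--Dreyer parametrization from $\PSL_n(\R)$ to all types. For the other groups they give a topological model of the space of positive representations. We use it to count components for the exceptional groups, and to settle the remaining case of the conjecture that the $\Theta$--positive representations are exactly those in the Cayley components.
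\end{abstract}

\maketitle

Let $S$ be a closed, connected, oriented surface of genus $g>1$ with fundamental group $\Gamma$, and let $G$ be a connected simple Lie group with trivial center. For some groups $G$, the space $\Hom(\Gamma,G)/G$ has components made entirely of discrete and faithful representations. Our goal is to put coordinates on these components.

When $G=\PSL_2(\R)$ they are two copies of Teichm\"uller space, and every maximal geodesic lamination of $S$ provides shear coordinates on them \cite{Thu, Bon}. When $G$ is split, Hitchin \cite{Hit} found a component which is a cell of dimension $(2g-2)\dim G$. Labourie \cite{Lab} and Fock--Goncharov \cite{FG} attached an equivariant curve of flags to each of its elements. Bonahon and Dreyer used this curve to prove the following, first for laminations with finitely many leaves \cite{BD1} and then in general \cite{BD2}.

\begin{thm}[Bonahon--Dreyer]
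\label{thm:BD}
For every maximal geodesic lamination of $S$, triangle and shear invariants parametrize the Hitchin component of $\PSL_n(\R)$ by the interior of a convex polytope of dimension $(2g-2)(n^2-1)$.
\end{thm}

Guichard and Wienhard \cite{GW} later placed Hitchin representations, and the maximal representations of \cite{BIW}, in the framework of \emph{$\Theta$--positivity}. Positive structures come in four families: the split groups, the Hermitian groups of tube type, the groups locally isomorphic to $\mathrm{SO}(p,q)$, and the exceptional family $F_{4(4)}$, $E_{6(2)}$, $E_{7(-5)}$, $E_{8(-24)}$. The $\Theta$--positive representations are Anosov \cite{GLW} and form a union of components \cite{BGLPW}. We denote by $\Pos_G(S)$ the space of their conjugacy classes, after fixing a choice of signs (\S\ref{subsect:FlagCurve}) which, for $\PSL_2(\R)$, selects one of the two Teichm\"uller components.

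For \emph{punctured} surfaces, framed positive representations were parametrized in \cite{FG} for split groups, and by Guichard, Rogozinnikov and Wienhard \cite{GRW} in general. For closed surfaces, there are descriptions by cutting along closed curves for split groups \cite[\S7]{FG} and symplectic groups \cite{Str}, and Pfeil \cite{Pf} deforms Anosov representations along laminations by shearing in the center of a Levi subgroup.

We extend Theorem~\ref{thm:BD} to all positive structures. Such a structure consists of an open semigroup $\Up$ in the unipotent radical of a parabolic subgroup. Let $L$ be the normalizer of $\Up$ in the Levi subgroup, and let $\omega$ be the involution of \S\ref{subsect:Structures}, which exchanges the parabolic subgroup with its opposite. The Bruhat decomposition gives a map $\mu\colon \Up\to L\omega$. Consider
$$
\cZ=\Bigl\{(A_i,B_i,u_j)\in L^{2g}\times(\Up)^{4g-4} :\ \prod_{i=1}^g[A_i,B_i]\prod_{j=1}^{4g-4}\mu(u_j)=1\Bigr\},
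$$
on which $L$ acts by conjugation.

\begin{thm}
\label{thm:Main}
Let $G$ have a positive structure, and let $\lambda$ be any maximal geodesic lamination of $S$. The triangle and shear invariants of \S\ref{sect:Invariants} define a homeomorphism
$$\Pos_G(S)\longrightarrow \cZ_\lambda/L,$$
where $\cZ_\lambda$ is the open subset of $\cZ$ defined by the finitely many Length Inequalities of \S\ref{subsect:Possible}. Both this map and its inverse are real analytic along real analytic families.
\end{thm}

In general the lengths which appear here are Lyapunov exponents. For split groups everything becomes linear.

\begin{thm}
\label{thm:Split}
If $G$ is split, of any type, every maximal geodesic lamination provides a real analytic diffeomorphism from the Hitchin component of $G$ to an open convex polyhedral cone of dimension $(2g-2)\dim G$.
\end{thm}

For the three other families, write $L=B\times H$, where $B$ is a central vector group and $H$ is semisimple. Let $Y$ be the symmetric space of $H$, and let $\theta_y$ be the Cartan involution attached to $y\in Y$. The positive structure also determines a split subalgebra $\fg_\Theta$ and an integer $\kappa$. The latter is $1$ in the Hermitian family, $p-1$ for $\mathrm{SO}(p,q)$ with $p<q$, and $3$ in the exceptional family. For $n=\kappa(4g-4)$, set
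$$
\cY=\Bigl\{(A_i,B_i,y_j)\in H^{2g}\times Y^{n} :\ \prod_{i=1}^g[A_i,B_i]\ \theta_{y_1}\theta_{y_2}\cdots\theta_{y_n}=1\Bigr\}.
$$

\begin{thm}
\label{thm:Model}
The space $\Pos_G(S)$ is homeomorphic to $\R^{(2g-2)\dim\fg_\Theta}\times\cY/H$.
\end{thm}

This statement has the same shape as the Cayley correspondence of Bradlow, Collier, Garc\'\i a-Prada, Gothen and Oliveira \cite{BCGGO}, which uses Higgs bundles to construct certain components of the character variety, the \emph{Cayley components}. These consist of $\Theta$--positive representations, and the first conjecture in the introduction of \cite{BCGGO} asserts that there are no other $\Theta$--positive representations. It is known for the first three families, and was open for the exceptional one; see the introduction of \cite{CTW}. Since Theorem~\ref{thm:Model} applies to all positive representations, it enables us to treat this last case.

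\begin{thm}
\label{thm:Components}
For the adjoint groups $F_{4(4)}$, $E_{6(2)}$, $E_{7(-5)}$, $E_{8(-24)}$ with their exceptional positive structure, the space of $\Theta$--positive representations has respectively $3$, $3$, $2$, $1$ components, and these are exactly the Cayley components. For the adjoint group $E_{7(-25)}$, the maximal representations with positive Toledo invariant form a connected space.
\end{thm}

In particular $E_{8(-24)}$ has only one Cayley component, as was expected in \cite[Remark~7.23]{BCGGO}.

Several of our tools come from earlier work. The slithering maps and the estimates on gaps are those of \cite{Bon, BD2}, and Bobb and Farre \cite{BF} already view slithering as a flat connection near the lamination. The parameters $u_j$ and the group $L$ are as in \cite{GRW}. Trading a representation for a local system on a branched double cover is the idea behind abelianization \cite{GMN, KR}. The new points in Theorem~\ref{thm:Main} are that the shear invariant is allowed to be non-commutative, and that the positivity of the representation built from given parameters is proved directly, through infinite products in a semigroup. The connectedness of the parameter space, which is used in \cite{BD1} and fails in general, is not needed. Higgs bundles only enter in \S\ref{sect:Global}.

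\section{Positive triples and quadruples of flags}
\label{sect:Flags}

\subsection{Positive structures}
\label{subsect:Structures}

We view $G$ as a closed subgroup of $\mathrm{GL}(\fg)$. Let $P_\Theta=L_\Theta U$ and $L_\Theta V$ be the opposite parabolic subgroups associated with the set of simple roots $\Theta$. The Lie algebra $\fu$ of $U$ is generated by irreducible $L_\Theta$--modules $\fu_\alpha$, $\alpha\in\Theta$, each of which is abelian. Let $\fl$ be the Lie algebra of $L_\Theta$. We use the following results of \cite{GW}; see also \cite[\S2]{GLW} and \cite[\S2.3]{GRW}.

\begin{enumerate}
\item[(a)] The open semigroup $\Up\subset U$ has $1$ in its closure $U^{\geq0}$. It is a connected component of the set of $u\in U$ such that $ux$ is transverse to $x$, where $x\in G/P_\Theta$ is the flag fixed by $V$. Its normalizer $L$ in $L_\Theta$ has finite index.

\item[(b)] Each $\fu_\alpha$ contains an $L$--invariant open convex cone $c_\alpha$. The identity component $L^\circ$ acts transitively on $\prod_\alpha c_\alpha$, and the stabilizer $C\subset L$ of a point $(e_\alpha)$ is a maximal compact subgroup. The $e_\alpha$ are part of Chevalley generators $(e_\alpha,h_\alpha,f_\alpha)$ of a split subalgebra $\fg_\Theta$. The span $\fb$ of the $h_\alpha$ is central in $\fl$, and $\fl=\fb\oplus\fs$ with $\fs$ semisimple without compact factor. In the split family $\fs=0$. Otherwise there is exactly one $\beta\in\Theta$ with $\dim\fu_\beta>1$.

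\item[(c)] If $\sigma_{\alpha_1}\cdots\sigma_{\alpha_q}$ is a reduced expression of the longest element in the Weyl group of $\fg_\Theta$, the map $(x_1,\dots,x_q)\mapsto\exp(x_1)\cdots\exp(x_q)$ is a diffeomorphism from $c_{\alpha_1}\times\dots\times c_{\alpha_q}$ to $\Up$.

\item[(d)] Let $(e,h,f)$ be the principal triple of $\fg_\Theta$ with $e=\sum r_\alpha e_\alpha$, $f=\sum r_\alpha f_\alpha$ and $r_\alpha>0$. Then $\alpha(h)=2$ for $\alpha\in\Theta$, the centralizer of $h$ is $L_\Theta$, and $\exp(te)\in\Up$ for $t>0$.
\end{enumerate}

The principal triple integrates to a subgroup $\PSL_2(\R)\subset G$. Let $\omega=\exp\frac\pi2(e-f)$. Then $\omega^2=1$ and $\omega U\omega=V$. The group $C$ fixes the $e_\alpha$ and $h_\alpha$, hence centralizes $\fg_\Theta$. As $L=L^\circ C$, the element $\omega$ normalizes $L$, and $N=L\cup L\omega$ is a group. Set $\Vp=\omega(\Up)^{-1}\omega$, with closure $V^{\geq0}$.

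\subsection{Oriented flags}

An \emph{oriented flag} is a point of $G/LU$, which is a finite cover of $G/P_\Theta$. Two oriented flags are \emph{transverse} if their images in $G/P_\Theta$ are. Let $F_\infty$ be the base point of $G/LU$, and $F_0=\omega F_\infty$. The stabilizer of the pair $(F_\infty,F_0)$ is $L$. A $k$--tuple of oriented flags, $k\geq2$, is \emph{positive} if it is in the $G$--orbit of
$$(F_\infty,\ F_0,\ u_1F_0,\ u_1u_2F_0,\ \dots,\ u_1\cdots u_{k-2}F_0)$$
for some $u_i\in\Up$. The $\PSL_2(\R)$--orbit of $F_\infty$ is a circle, and counterclockwise tuples on it are positive by (d).

\begin{lem}
\label{lem:Tuples}
\begin{enumerate}
\item Positive $k$--tuples form a connected component of the space of pairwise transverse $k$--tuples.
\item Cyclic permutations and subtuples of positive tuples are positive.
\item If $(X,X',Z_1,\dots,Z_r)$ and $(X',X,W_1,\dots,W_s)$ are positive, then so is $(X,W_1,\dots,W_s,X',Z_1,\dots,Z_r)$.
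\item A positive triple is determined by its image in $(G/P_\Theta)^3$.
\end{enumerate}
\end{lem}

\begin{proof}
Positive tuples are pairwise transverse and form a connected set. Given a pairwise transverse tuple $(X_j)$, choose $p\in G$ such that $p^{-1}X_1=F_\infty$ and such that $p^{-1}X_2$ is in the fiber of $F_0$ over $G/P_\Theta$. This $p$ is unique up to $L$, and can locally be chosen continuously. For $j\geq2$ write $p^{-1}X_j=n_jX_j'$, with $n_j\in U$ and $X'_j$ in the same finite fiber. The tuple is positive exactly when all $X_j'$ equal $F_0$ and all $n_j^{-1}n_{j+1}$ are in $\Up$. By (a) this is an open and closed condition, which proves (1).

A cyclic permutation permutes the components, and preserves the counterclockwise tuples of the circle. It therefore preserves positivity. Erasing the last entry does too, whence (2).

For (3), use (2) to write $(X,W_1,\dots,W_s,X')$ as $p(F_\infty,F_0,\dots,u_1\cdots u_sF_0)$. Then $pu_1\cdots u_s$ sends $(F_\infty,F_0)$ to $(X,X')$. Since $L$ normalizes $\Up$, the flags $Z_i$ are obtained by continuing this product with further elements of $\Up$.

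Finally, if $p(F_\infty,F_0,uF_0)$ and $(F_\infty,F_0,u'F_0)$ have the same image, then $p\in L_\Theta$ and $pup^{-1}=u'$. By (a), $p\in L$, and the two triples are equal.
\end{proof}

The triple $(F_\infty,X,F_0)$ is positive exactly when $X\in(\Up)^{-1}F_0$. Applying $\omega$ and a cyclic permutation, we find
\begin{equation}
\label{eq:Diamond}
\Up F_0=\Vp F_\infty,\qquad (\Up)^{-1}F_0=(\Vp)^{-1}F_\infty .
\end{equation}

\subsection{Infinite products}

Call a family $(s_i)$ in $G$, indexed by a countable totally ordered set, \emph{summable} if $\sum\|s_i-1\|<\infty$. Its finite subproducts then stay in a compact subset of $G$, and inserting new factors changes such a product by at most a constant times the sum of their $\|s_i-1\|$. Hence the finite subproducts, taken in increasing order, converge to an element $\prod^\to s_i\in G$. Define $\prod^\leftarrow s_i$ similarly, with the decreasing order.

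\begin{lem}
\label{lem:Reverse}
If $(s_i)$ is summable, $m_i=\prod^\to_{j<i}s_j$ and $\Sigma_i=m_is_im_i^{-1}$, then $\prod^\leftarrow\Sigma_i=\prod^\to s_i$. The same equality holds if $(\Sigma_i)$ is summable, $m_i=\prod^\leftarrow_{j<i}\Sigma_j$ and $s_i=m_i^{-1}\Sigma_im_i$.
\end{lem}

\begin{proof}
For a finite family the product telescopes. Restricting to a finite set of indices $I$ changes each $\Sigma_i$, $i\in I$, by $O\bigl(\|s_i-1\|\sum_{j\notin I}\|s_j-1\|\bigr)$, so that we can pass to the limit. The second statement is the first one applied to $(\Sigma_i^{-1})$.
\end{proof}

\begin{lem}
\label{lem:PositiveProduct}
Let $M=\prod^\to s_i$ for a non-empty summable family in $\Up\cup\Vp$. If all $s_i$ are in $\Up$, then $(F_\infty,F_0,MF_0)$ is positive. If all are in $\Vp$, then $(F_\infty,F_0,MF_\infty)$ is positive. Otherwise $(F_\infty,F_0,MF_0,MF_\infty)$ is positive.
\end{lem}

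\begin{proof}
An open subsemigroup $\cS$ of a topological group satisfies $\overline\cS\cS\overline\cS\subset\cS$. Indeed, if $a\in\overline\cS$ and $s\in\cS$, then $as=a'(a'^{-1}as)\in\cS$ for $a'\in\cS$ close to $a$, and similarly on the right. With \eqref{eq:Diamond}, this settles the first two cases.

Let $u\in\Up$ and $v\in\Vp$. By \eqref{eq:Diamond}, $uvF_\infty\in\Vp F_\infty$, so that $uv=v'mu'$ with $v'\in\Vp$, $m\in L$ and $u'\in U$. Then $u'^{-1}F_0=v^{-1}u^{-1}F_0$ is in $(\Up)^{-1}F_0$, again by \eqref{eq:Diamond}, and $u'\in\Up$. Together with the symmetric argument, this shows that
$$\cS=\Up L\Vp=\Vp L\Up$$
is an open subsemigroup of $G$. It is stable under multiplication by $\Up$ and $\Vp$ on both sides, and its closure contains all subproducts of our family. Since $UL_\Theta V$ and $VL_\Theta U$ are open and their decompositions are continuous, an element of $\overline\cS$ close to $1$ lies in both $U^{\geq0}LV^{\geq0}$ and $V^{\geq0}LU^{\geq0}$.

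Cut the index set into finitely many intervals, each of which is a single index or has $\sum\|s_i-1\|$ very small. Suppose that one interval contains $i<j$ with $s_i$ and $s_j$ of different types. By the above, the subproduct from $i$ to $j$ is in $\cS$, and therefore so is $M$. Otherwise the product over each interval is in $\Up$ or in $\Vp$, both types occur, and again $M\in\cS$. Writing $M=umv$, we get $MF_0=uF_0$ and $MF_\infty\in u\Up F_0$.
\end{proof}

\subsection{The holonomy of a positive triple}
\label{subsect:Mu}

For $u\in\Up$, write $uF_0=vF_\infty$ with $v\in\Vp$. Then $v^{-1}u\omega\in LU$, so that
\begin{equation}
\label{eq:Mu}
u=v\,\mu(u)\,v'\qquad\text{with }\mu(u)\in L\omega,\ v'\in V.
\end{equation}
The decomposition of an element of $VL_\Theta\omega V$ is unique. Thus $\mu$ is analytic and commutes with conjugation by $L$. We now compute it, following the method used for split groups in \cite{BZ}.

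Let $B=\exp\fb$, and let $H\subset L$ consist of the elements with determinant $\pm1$ on each $\fu_\alpha$. Then $L=B\times H$, the Lie algebra of $H$ is $\fs$, and $H=H^\circ C$. The symmetric space $Y=H/C$ is the set of rays of $c_\beta$; call $o$ its base point. In the split family $H$ is trivial.

The element $w_\alpha=\exp\frac\pi2(e_\alpha-f_\alpha)$ acts on $\fb$ as the reflection $\sigma_\alpha$, centralizes $C$, and normalizes $H$. If $\alpha\neq\beta$, then $H$ fixes $e_\alpha$ and commutes with $w_\alpha$. The space $\fu_{-\beta}\oplus\fl\oplus\fu_\beta$ is a module for $(e_\beta,h_\beta,f_\beta)$ with weights $-2$, $0$, $2$. Hence $w_\beta$ acts on $\fl$ as an involution whose fixed space is the centralizer of $e_\beta$. On $\fs$ this centralizer is the Lie algebra of $C$, so $w_\beta$ induces a Cartan involution $\theta$ of $H$. In $\widehat H=H\rtimes\langle\theta\rangle$, set $\theta_y=k\theta k^{-1}$ for $y=kC\in Y$.

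Fix a reduced expression as in (c), and let $\kappa$ be the number of indices with $\alpha_i=\beta$. Write $x_i=e^{\tau_i}\Ad(k_i)e_{\alpha_i}$, with $\tau_i\in\R$, $k_i\in H$, and $k_i=1$ if $\alpha_i\neq\beta$. This identifies $\Up$ with $\R^q\times Y^\kappa$. Let $h_i'=\sigma_{\alpha_1}\cdots\sigma_{\alpha_{i-1}}(h_{\alpha_i})$. These are the positive coroots of $\fg_\Theta$.

\begin{lem}
\label{lem:MuFormula}
The element $\omega$ acts on $H$ as $\theta^\kappa$. If $u\in\Up$ has coordinates $(\tau_1,\dots,\tau_q,y_1,\dots,y_\kappa)$, then
$$\mu(u)=\exp\Bigl(\sum_i\tau_ih_i'\Bigr)\,\bigl(\theta_{y_1}\cdots\theta_{y_\kappa}\theta^{-\kappa}\bigr)\,\omega .$$
\end{lem}

\begin{proof}
Conjugating the relation $\exp(e_\alpha)=\exp(f_\alpha)w_\alpha\exp(f_\alpha)$ by $L$, we find
$$\exp(x_i)\in Vn_iV,\qquad n_i=\exp(\tau_ih_{\alpha_i})\,k_iw_{\alpha_i}k_i^{-1}.$$
Write $V=\exp(\fu_{-\alpha_i})V'$, where $V'$ corresponds to the other negative weights of $\fb$. The element $n_i$ normalizes $V'$. Since the expression is reduced, $n_1\cdots n_{i-1}$ conjugates $\exp(\fu_{-\alpha_i})$ into $V$. Hence $n_1\cdots n_{i-1}Vn_i\subset Vn_1\cdots n_iV$, and $u\in Vn_1\cdots n_qV$ by induction. The product $n_1\cdots n_q$ sends $h$ to $-h$, so it belongs to $L_\Theta\omega$ and equals $\mu(u)$.

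After moving the $w_{\alpha_i}$ to the right, it remains to check that $m=w_{\alpha_1}\cdots w_{\alpha_q}\omega$ is trivial. The case where all $x_i=e_{\alpha_i}$ shows that $m\in L$. Also, $m$ lies in a compact subgroup of the connected group $G_\Theta$ with Lie algebra $\fg_\Theta$, and it centralizes $\fb$. It therefore multiplies each $e_\alpha$ by $\pm1$, and the sign is $+$ because $m\in L$. So $m$ is central in $G_\Theta$. This center is trivial, because the weights of $\fb$ on $\fg$ are in the root lattice of $\fg_\Theta$.
\end{proof}

\section{Invariants of positive representations}
\label{sect:Invariants}

\subsection{The topological data}
\label{subsect:Data}

Fix a hyperbolic metric on $S$ and a maximal geodesic lamination $\lambda$, with complementary ideal triangles $T_1,\dots,T_{4g-4}$. Let $S_0$ be obtained from $S$ by removing the centers of these triangles. Denote by $\widetilde\lambda$ and $\widetilde S_0$ the preimages of $\lambda$ and $S_0$ in the universal cover $\widetilde S$. From now on leaves and triangles are those of $\widetilde\lambda$, and $\ell_+$, $\ell_-$ are the head and tail of an oriented leaf $\ell$.

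For two leaves $\ell$ and $\ell'$, let $[\ell,\ell']$ consist of $\ell$, $\ell'$ and the leaves that separate them; we say that these lie \emph{between} $\ell$ and $\ell'$. Let $k$ be a geodesic arc from $\ell$ to $\ell'$. Orientations of leaves of $[\ell,\ell']$ are \emph{parallel} if they cross $k$ in the same direction. A triangle $T$ which separates $\ell$ from $\ell'$ has two sides $\ell_T$, $\ell_T'$ in $[\ell,\ell']$, with $\ell_T$ closer to $\ell$. They share a vertex $v_T$. We order these triangles from $\ell$ to $\ell'$. The \emph{depth} $r(T)$ is the signed distance along $\ell_T$, counted towards $v_T$, from the projection of the center of $T$ to the point $k\cap\ell_T$. The following facts are classical \cite{BS, Bon}.

\begin{lem}
\label{lem:Gaps}
The set $k\cap\widetilde\lambda$ has length $0$, and the end points of the leaf through a point of this set are Lipschitz functions of that point. The gap $k\cap T$ has length $O(e^{-r(T)})$. Finitely many triangles have negative depth, and the number of those with depth in $[j,j+1]$ is bounded independently of $j$. \qed
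\end{lem}

The complement of a triangle consists of three closed half-planes. A set of leaves is \emph{aligned} if, for every triangle, one of these half-planes contains no leaf of the set. Three leaves are aligned exactly when one of them lies between the other two. Indeed, if none does, the last leaf of $[\ell,\ell']\cap[\ell,\ell'']$ cannot be a limit of leaves on its far side. It therefore bounds a triangle, whose three half-planes contain $\ell$, $\ell'$ and $\ell''$. The converse is clear.

\begin{lem}
\label{lem:FlatBundles}
For any group $Q$, a flat principal $Q$--bundle on $S_0$ is equivalent to the following $\Gamma$--equivariant data: a right $Q$--torsor $E_\ell$ for each leaf, and isomorphisms $\tau_{\ell'\ell}\colon E_\ell\to E_{\ell'}$ such that $\tau_{\ell''\ell'}\tau_{\ell'\ell}=\tau_{\ell''\ell}$ whenever $\ell$, $\ell'$, $\ell''$ are aligned.
\end{lem}

\begin{proof}
For an aligned set $\cA$, let $W_\cA\subset\widetilde S_0$ be the set of points all of whose nearest leaves are in $\cA$. We make three observations.

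First, every point of $\widetilde S_0$ has a neighborhood contained in some $W_\cA$. This is clear inside a triangle. On $\widetilde\lambda$, it holds because a small ball cannot meet all three sides of a triangle.

Second, loops in $W_\cA$ are null-homotopic in $\widetilde S_0$. Indeed, the center of each triangle is joined to infinity outside $W_\cA$, by the ray which enters orthogonally a half-plane containing no leaf of $\cA$. So such a loop encloses no center.

Third, any two leaves $\ell$ and $\ell'$ are joined by a path in $W_{[\ell,\ell']}$. The short gaps of $k$ already lie in this set, and each of the finitely many others can be rerouted inside its triangle.

Call a path from $\ell$ to $\ell'$ \emph{direct} if it lies in some $W_\cA$. Since $\cA\cup[\ell,\ell']$ is still aligned, direct paths from $\ell$ to $\ell'$ exist and are all homotopic. Given a flat bundle, let $E_\ell$ be its set of flat sections over $\ell$, and let $\tau_{\ell'\ell}$ be the transport along a direct path. Conversely, given $(E_\ell,\tau)$, take as fiber over a point the torsor $E_\ell$ of a nearest leaf, two nearest leaves being identified by $\tau$. The maps $\tau$ trivialize this bundle over each $W_\cA$, compatibly on overlaps, and so make it flat. These constructions are inverse to each other, since by the first observation every path between leaves is homotopic to a concatenation of direct paths.
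\end{proof}

For instance, the two orientations of each leaf, transported to parallel orientations, define a double cover $\widehat S_0\to S_0$. Its monodromy $\epsilon\colon\pi_1(S_0)\to\Z/2$ is non-trivial around each puncture.

Choose a base point on an oriented leaf $\ell_0$, and standard generators of $\pi_1(S_0)$ with $\prod[a_i,b_i]\prod c_j=1$. The loop $c_j$ follows a path $\gamma_j$ to a side of $T_j$, turns counterclockwise around the center of $T_j$, and comes back. Pushing a puncture around $a_i$ changes $\epsilon(b_i)$ and vice versa, so we can arrange that $\epsilon(a_i)=\epsilon(b_i)=0$. Adding one turn to $\gamma_j$ if needed, we also arrange that $T_j$ is to the right of its side, for the orientation transported from $\ell_0$ along $\gamma_j$.

\subsection{The flag curve of a positive representation}
\label{subsect:FlagCurve}

A representation $\rho\colon\Gamma\to G$ is \emph{positive} if there is a continuous equivariant map $\xi\colon\partial_\infty\widetilde S\to G/LU$, its \emph{flag curve}, which sends counterclockwise tuples to positive tuples. The space of conjugacy classes of such representations is $\Pos_G(S)$. An example is the holonomy $\rho_0\colon\Gamma\to\PSL_2(\R)\subset G$ of our metric.

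A \emph{sign change} is an automorphism of $\fg$ acting trivially on $\fl$ and by a sign on each $\fu_{\pm\alpha}$. The positive tuples of \cite{GW, GLW} are the projections of ours to $G/P_\Theta$ and their images under sign changes. In \cite{GLW}, $\rho$ is called $\Theta$--positive if there is an equivariant map to $G/P_\Theta$, defined on a non-empty invariant subset of $\partial_\infty\widetilde S$, which is positive in this sense. Theorem~A of that article and the remarks that follow it state that $\rho$ is then $\Theta$--Anosov, and that the map extends to its limit map, which is H\"older continuous and transverse.

\begin{prop}
\label{prop:FlagCurve}
Every $\Theta$--positive representation is conjugate to a positive one by a sign change. If an equivariant map from a non-empty invariant subset of $\partial_\infty\widetilde S$ to $G/LU$ sends counterclockwise tuples to positive tuples, then $\rho$ is positive and its flag curve extends this map.
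\end{prop}

\begin{proof}
In both cases, after a sign change in the first one, the limit map sends some counterclockwise triple to the projection of a positive triple. By Lemma~\ref{lem:Tuples} and connectedness, the image of every counterclockwise triple $(x,y,z)$ then has a unique positive lift, which varies continuously. Its first entry is independent of $(y,z)$, again by connectedness; call it $\xi(x)$. By cyclic invariance the lift is $(\xi(x),\xi(y),\xi(z))$. For a longer tuple $(x_j)$, the positivity of the triples coming from $(x_1,x_j,x_{j+1})$ gives that of the tuple. In the second case, $\xi$ extends the given map by Lemma~\ref{lem:Tuples}(4).
\end{proof}

We recall from \cite{Lab, GWa} the contraction property of Anosov representations. Let $\|\cdot\|_y$, $y\in\widetilde S$, be a continuous equivariant family of norms on $\fg$. There are $C,c>0$ such that
\begin{equation}
\label{eq:Anosov}
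\|X\|_{y_t}\leq Ce^{-ct}\|X\|_{y_0}
\end{equation}
for every geodesic ray $(y_t)_{t\geq0}$ ending at $x$ and every $X$ in the nilradical of $\xi(x)$. The Anosov property is open, also among representations in $G_\C$. The limit map depends continuously on $\rho$, and the constants in \eqref{eq:Anosov} are locally uniform. In a holomorphic family, each flag $\xi(x)$ varies holomorphically \cite[\S6]{BCLS}.

We say that a positive $\rho$ is \emph{normalized} if $\xi$ sends the head and tail of $\ell_0$ to $F_\infty$ and $F_0$. If $\mathcal R$ is the space of normalized representations, then $\Pos_G(S)=\mathcal R/L$. We normalize $\rho_0$ inside $\PSL_2(\R)$.

\subsection{Shear invariants}
\label{subsect:Shear}

Let $\rho\in\mathcal R$. A \emph{frame} of an oriented leaf $\ell$ is an element $p\in G$ with $pF_\infty=\xi(\ell_+)$ and $pF_0=\xi(\ell_-)$. The frames of $\ell$, for both orientations, form a right $N$--torsor $E_\ell$. The group $\Gamma$ acts on frames by $\rho$.

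Let $T$ separate $\ell$ from $\ell'$. Let $\Sigma_T$ be the element of the unipotent radical of $\xi(v_T)$ which sends the flag at the other end of $\ell_T$ to the flag at the other end of $\ell_T'$. The next statement constructs the \emph{slithering map} of \cite[\S5.1]{BD2} in our setting.

\begin{lem}
\label{lem:Slithering}
The family $(\Sigma_T)$ is summable. The product $\Sigma_{\ell'\ell}=\prod^\leftarrow\Sigma_T$ sends frames of $\ell$ to frames of $\ell'$ with the parallel orientation.
\end{lem}

\begin{proof}
The vector $\log\Sigma_T$ has bounded norm at the projection of the center of $T$ to $\ell_T$, because there are finitely many $\Gamma$--orbits of triangles. By \eqref{eq:Anosov} and the compactness of $k$,
\begin{equation}
\label{eq:Decay}
\|\Sigma_T-1\|=O(e^{-cr(T)}).
\end{equation}
Summability follows from Lemma~\ref{lem:Gaps}.

Now keep only the $O(R)$ triangles of depth at most $R$. By Lemma~\ref{lem:Gaps}, the components of the complement of their gaps in $k$ have length $O(e^{-R})$. Across each component, the pair of flags attached to a leaf therefore moves by $O(e^{-aR})$, where $a$ is a H\"older exponent of $\xi$. Each $\Sigma_T$ sends the pair of $\ell_T$ exactly to that of $\ell_T'$, and the subproducts are uniformly Lipschitz on $G/LU$. So the finite product sends the pair of $\ell$ to within $O(Re^{-aR})$ of the pair of $\ell'$. Let $R$ tend to $\infty$.
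\end{proof}

The maps $p\mapsto\Sigma_{\ell'\ell}\,p$ satisfy the hypotheses of Lemma~\ref{lem:FlatBundles}. They define a flat $N$--bundle $E^\rho$ on $S_0$, with $E^\rho/L=\widehat S_0$ and with a base frame $p_0=1\in E_{\ell_0}$. The \emph{shear invariant} of $\rho$ is its holonomy $\eta\colon\pi_1(S_0)\to N$. Our convention is that the transport along a loop $\gamma$ sends $p_0\eta(\gamma)$ to $p_0$. Note that $A_i=\eta(a_i)$ and $B_i=\eta(b_i)$ are in $L$.

\subsection{Invariants of triangles}

Lift $\gamma_j$ to a path starting on $\ell_0$, and transport $p_0$ along it. We get a frame $p_j$ of a side of a lift of $T_j$, which has this triangle on its right. The flags at the vertices are then $p_j(F_\infty,F_0,u_jF_0)$ for a unique $u_j\in\Up$. This is the \emph{triangle invariant} of $T_j$.

Conjugating $\rho$ by an element of $L$ conjugates $\eta$ and the $u_j$ by the same element.

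\subsection{Lengths}
\label{subsect:Lengths}

Let $E$ be any flat $N$--bundle on $S_0$ with $E/L=\widehat S_0$. It is a flat $L$--bundle over $\widehat S_0$, so it has associated flat vector bundles $E(\fu_\alpha)$ and $E(\fu)$ over $\widehat S_0$. Endow them with continuous norms. The preimage $\widehat\lambda\subset\widehat S_0$ of $\lambda$ is compact, and carries the unit speed flow along its oriented leaves. Let $P_t$ be the parallel transport along this flow. For an ergodic invariant probability measure $\nu$ on $\widehat\lambda$, the \emph{$\alpha$--length} of $\nu$ is
$$\Lambda_\alpha(\nu)=-\lim_{t\to\infty}\frac1t\int\log\bigl\|P_t|_{E(\fu_\alpha)}\bigr\|\,d\nu .$$
There are only finitely many such $\nu$. Indeed they are linearly independent, and each is determined by the weights it induces on a train track \cite{PH}. If $\lambda$ has finitely many leaves, they correspond to the oriented closed leaves.

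\begin{lem}
\label{lem:Contraction}
All $\Lambda_\alpha(\nu)$ are positive if and only if there are $C,c>0$ with $\|P_t|_{E(\fu)}\|\leq Ce^{-ct}$ on $\widehat\lambda$ for all $t\geq0$. This estimate persists, with uniform constants, under small real or complex perturbations of the holonomy.
\end{lem}

\begin{proof}
For a continuous subadditive cocycle over a flow on a compact metric space, the growth rate of the maximum is the supremum of the growth rates for ergodic measures \cite{Sch}. This gives the equivalence for each $E(\fu_\alpha)$. We pass to $E(\fu)$ by noting that it is a quotient of a sum of tensor products of these bundles. Finally, the estimate holds as soon as $\|P_{t_0}\|<1$ on $\widehat\lambda$ for one $t_0>0$, which is an open condition on the holonomy.
\end{proof}

\section{Relations between invariants}
\label{sect:Relations}

\begin{prop}
\label{prop:TriangleRelation}
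For every $\rho\in\mathcal R$ and every $j$, $\eta(c_j)=\mu(u_j)$.
\end{prop}

\begin{proof}
Translate by $p_j^{-1}$, so that the vertices $x$, $y$, $z$ of the triangle carry the flags $F_\infty$, $F_0$, $uF_0$, with $u=u_j$. Write $u=v\mu(u)v'$ as in \eqref{eq:Mu}. We transport the frame $1$ of the side $yx$ clockwise around the center. Across the corner at $x$ it becomes the frame $u$ of $zx$. The unipotent radical at $z$ is $uVu^{-1}$, so across the corner at $z$ it becomes the unique frame of the side $zy$ which lies in $uV$. This is $uv'^{-1}=v\mu(u)$, since $v$ is a frame of $yz$. Crossing the corner at $y$ multiplies on the left by $v^{-1}$, and we end with $\mu(u)$.
\end{proof}

\begin{prop}
\label{prop:LengthsPositive}
For every $\rho\in\mathcal R$, all the lengths of $E^\rho$ are positive.
\end{prop}

\begin{proof}
Over an oriented leaf $\ell$, the map $[p,X]\mapsto\Ad(p)X$ identifies $E^\rho(\fu)$ with the nilradical of $\xi(\ell_+)$, and it commutes with the transport along $\ell$. A local flat section of $E^\rho$ has the form $\ell\mapsto\Sigma_{\ell\ell_1}p$. It stays in a compact subset of $G$, since the $\Sigma_{\ell\ell_1}$ are subproducts of one summable family. By compactness of $\widehat\lambda$, our identification distorts norms by a bounded factor. Now apply \eqref{eq:Anosov} and Lemma~\ref{lem:Contraction}.
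\end{proof}

\section{Parametrizing the space of positive representations}
\label{sect:Parametrizing}

\subsection{The space of possible invariants}
\label{subsect:Possible}

Recall that $\cZ$ is the set of $z=(A_i,B_i,u_j)\in L^{2g}\times(\Up)^{4g-4}$ which satisfy the following relation.

\medskip
\noindent\textsc{Holonomy Equality.}
$\prod_i[A_i,B_i]\prod_j\mu(u_j)=1$.
\medskip

Such a point defines a homomorphism $\pi_1(S_0)\to N$, sending $a_i$, $b_i$, $c_j$ to $A_i$, $B_i$, $\mu(u_j)$. It therefore defines a flat $N$--bundle $E$ on $S_0$, with a base frame $p_0$ and with $E/L=\widehat S_0$. Let $\cZ_\lambda\subset\cZ$ be defined by the following conditions on $E$.

\medskip
\noindent\textsc{Length Inequalities.}
$\Lambda_\alpha(\nu)>0$ for every $\alpha\in\Theta$ and each of the finitely many ergodic measures $\nu$ on $\widehat\lambda$.
\medskip

This subset is open by Lemma~\ref{lem:Contraction}. By \S\ref{sect:Relations}, our invariants define an $L$--equivariant map $\Phi\colon\mathcal R\to\cZ_\lambda$. Theorem~\ref{thm:Main} follows from the next statement by taking quotients.

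\begin{thm}
\label{thm:Phi}
The map $\Phi\colon\mathcal R\to\cZ_\lambda$ is a homeomorphism. Both $\Phi$ and $\Phi^{-1}$ send real analytic families to real analytic families.
\end{thm}

\subsection{Proof that $\Phi$ is a homeomorphism}

Fix $z\in\cZ_\lambda$, and let $(E_\ell,\tau)$ describe its flat bundle $E$. Each $p\in E_\ell$ determines an orientation of $\ell$. We will realize the elements of $E_\ell$ as frames for a positive representation.

We start with a single triangle. Let $p_j$ be the transport of $p_0$ along the lift of $\gamma_j$, and let $T$ be the corresponding lift of $T_j$. Place the flags $F_\infty$, $F_0$, $u_jF_0$ at its vertices. The frames of its three sides, with the unipotent transports across its corners, form a flat bundle on the closure of $T$ minus its center. By the computation of Proposition~\ref{prop:TriangleRelation}, the holonomy of this bundle in the frame $1$ is $\mu(u_j)$. This is also the holonomy of $E$ in the frame $p_j$. So there is a unique isomorphism $\phi_T$ from $E$ to this bundle such that $\phi_T(p_j)=1$. We define these \emph{charts} $\phi_T$ for all other triangles by $\Gamma$--invariance.

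Now let $p\in E_\ell$, and let $\ell'$ be another leaf. For a triangle $T$ separating $\ell$ from $\ell'$, let $p_T$ and $p_T'$ be the transports of $p$ to $\ell_T$ and $\ell_T'$, and set
$$s_T=\phi_T(p_T)^{-1}\phi_T(p_T').$$
This element is in $U$ if $v_T$ is the head of $\ell_T$, and in $V$ if it is the tail. If $\ell'$ is to the right of $\ell$, then $s_T\in\Up\cup\Vp$ by Lemma~\ref{lem:Tuples}(2) and \eqref{eq:Diamond}. Replacing $p$ by $pm$, with $m\in N$, replaces $s_T$ by $m^{-1}s_Tm$.

\begin{lem}
\label{lem:Summable}
We have $\|s_T-1\|=O(e^{-cr(T)})$ for some $c>0$. In particular, the family $(s_T)$ is summable.
\end{lem}

\begin{proof}
Replacing $p$ by $p\omega$ exchanges heads and tails, so it suffices to consider the triangles for which $v_T$ is the head. Then $[p_T,\log s_T]$ is a flat section of $E(\fu)$ along the oriented leaf $\ell_T$, and it only depends on $T$ and on the ordered pair of sides $(\ell_T,\ell_T')$. There are finitely many such data up to $\Gamma$, so its norm at the projection of the center of $T$ is bounded. By Lemma~\ref{lem:Contraction}, its norm at $k\cap\ell_T$ is $O(e^{-cr(T)})$. The frames $p_T$ are values of a flat section along one compact direct path, which agrees with $k$ outside finitely many gaps. Hence this norm is uniformly comparable to $\|\log s_T\|$.
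\end{proof}

For $p\in E_\ell$ and $p'\in E_{\ell'}$, write $p'=\tau_{\ell'\ell}(p)m$ with $m\in N$, and define
$$M(p,p')=\Bigl(\textstyle\prod^\to s_T\Bigr)m\in G,$$
the product being empty if $\ell=\ell'$. This function is $\Gamma$--invariant. It satisfies $M(pm_1,p'm_2)=m_1^{-1}M(p,p')m_2$ and $M(p',p)=M(p,p')^{-1}$.

\begin{lem}
\label{lem:Cocycle}
For all $p$, $p'$, $p''$, we have $M(p,p')M(p',p'')=M(p,p'')$.
\end{lem}

\begin{proof}
If the three leaves are aligned, this amounts to cutting a product in two. If they are the three sides of a triangle $T$, it holds because $M(p,p')=\phi_T(p)^{-1}\phi_T(p')$ for sides of $T$. In the remaining case they lie in the three half-planes of some triangle $T$. By the first case, each $M$ then factors through the corresponding sides of $T$, and we conclude by the second case.
\end{proof}

Set $\phi(p)=M(p_0,p)$ and $\rho(\gamma)=\phi(\gamma p_0)$. By Lemma~\ref{lem:Cocycle}, $\phi(\gamma p)=\rho(\gamma)\phi(p)$, and $\rho\colon\Gamma\to G$ is a homomorphism. On the sides of a triangle $T$, the map $\phi$ is a left translate of $\phi_T$.

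If $p\in E_\ell$, define $\xi(\ell_+)=\phi(p)F_\infty$, for the orientation given by $p$. This only depends on the point $\ell_+$. Indeed, if $p$ and $p'$ orient $\ell$ and $\ell'$ towards the same point, this point is the vertex $v_T$ of every triangle between them, and $M(p,p')\in UL$. We thus have a $\rho$--equivariant map $\xi$ on the set of end points of leaves. Replacing $p$ by $p\omega$ shows that $\xi(\ell_-)=\phi(p)F_0$.

\begin{lem}
\label{lem:Positive}
The map $\xi$ sends counterclockwise tuples to positive tuples.
\end{lem}

\begin{proof}
The vertices of a triangle have positive image, by construction of the charts.

Next consider distinct leaves $\ell$ and $\ell'$. Choose $p\in E_\ell$ such that $\ell'$ is to the right of $\ell$, and give $\ell'$ the parallel orientation. Then $\phi(p)^{-1}$ sends the flags at $\ell_+$, $\ell_-$, $\ell'_-$, $\ell'_+$ to $F_\infty$, $F_0$, $MF_0$, $MF_\infty$, where $M=\prod^\to s_T$ has all its factors in $\Up\cup\Vp$. If $\ell_+=\ell_+'$, no factor is in $\Vp$. Conversely, suppose that no factor is in $\Vp$. The head of a leaf is then a Lipschitz function on the null set $k\cap\widetilde\lambda$ which takes the same value at both ends of each gap, so $\ell_+=\ell'_+$. The same holds for tails and $\Up$. Lemma~\ref{lem:PositiveProduct} now shows that the three or four end points of $\ell$ and $\ell'$ have positive image.

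Finally consider a finite set $\cA$ of leaves. Finitely many triangles have leaves of $\cA$ in all three of their half-planes; add their sides to $\cA$. This creates no new such triangle, because a half-plane of another triangle which contains an added side also contains an original leaf. Hence each component of the complement of the leaves of $\cA$ is one of these triangles, or is bounded by at most two leaves. The ideal polygon spanned by the end points of $\cA$ is thus cut by $\cA$ into pieces of the two kinds considered above. We glue them one at a time by Lemma~\ref{lem:Tuples}(3), and pass to subtuples by Lemma~\ref{lem:Tuples}(2).
\end{proof}

By Proposition~\ref{prop:FlagCurve}, $\rho$ is positive and its flag curve extends $\xi$. It is normalized since $\phi(p_0)=1$. Setting $\Psi(z)=\rho$, we obtain a map $\Psi\colon\cZ_\lambda\to\mathcal R$.

\begin{lem}
The maps $\Phi$ and $\Psi$ are inverse to each other.
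\end{lem}

\begin{proof}
Let $\rho=\Psi(z)$. The map $\phi$ identifies $E_\ell$ with the set of frames of $\ell$ for $\rho$. For $p\in E_\ell$ and $T$ separating $\ell$ from $\ell'$, we have $\phi(p_T)=\phi(p)\prod^\to_{T'<T}s_{T'}$ and $\Sigma_T=\phi(p_T)s_T\phi(p_T)^{-1}$. Lemma~\ref{lem:Reverse} gives
$$\Sigma_{\ell'\ell}\,\phi(p)=\phi(p)\textstyle\prod^\to s_T=\phi(\tau_{\ell'\ell}\,p).$$
So $\phi$ is an isomorphism of flat bundles $E\to E^\rho$ which respects base frames. As it restricts to translates of the charts, the triangle invariants of $\rho$ are the $u_j$. Therefore $\Phi(\rho)=z$.

Conversely, let $z=\Phi(\rho)$. Its bundle is $E^\rho$, and its charts are left translates of the inclusion of frames in $G$. Thus $p_T=\Sigma_{\ell_T\ell}\,p$ and $s_T=p_T^{-1}\Sigma_Tp_T$. The second part of Lemma~\ref{lem:Reverse} gives $\prod^\to s_T=p^{-1}\Sigma_{\ell'\ell}\,p$, that is, $M(p,p')=p^{-1}p'$. In particular $M(p_0,\gamma p_0)=\rho(\gamma)$, and $\Psi(z)=\rho$.
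\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:Phi}]
Each coordinate of $\Phi(\rho)$ is an analytic function of finitely many matrices $\rho(\gamma)$, flags $\xi(x)$ and maps $\Sigma_{\ell'\ell}$. Each $\Sigma_T$ is continuous in $\rho$, and \eqref{eq:Decay} is locally uniform in $\rho$. So $\Phi$ is continuous. A real analytic family in $\mathcal R$ locally extends to a holomorphic family of Anosov representations in $G_\C$. The $\Sigma_T$ then extend holomorphically and \eqref{eq:Decay} remains uniform, so that $\Sigma_{\ell'\ell}$ is a uniform limit of holomorphic functions.

In the same way, $\Psi(z)(\gamma)=M(p_0,\gamma p_0)$. Each $s_T$ is an analytic function of $z$, being a conjugate, by a word in the holonomy and $\omega$, of one of finitely many elements determined by the $u_j$. By Lemma~\ref{lem:Contraction}, the estimate of Lemma~\ref{lem:Summable} is locally uniform in $z$, and on a complex neighborhood of any analytic family. The same conclusions follow for $\Psi$.
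\end{proof}

\subsection{The shape of the parameter space}
\label{subsect:Shape}

By Lemma~\ref{lem:MuFormula}, the map which sends $bk\omega^i$ to $(b\omega^i,k\theta^{\kappa i})$, for $b\in B$ and $k\in H$, is an injective homomorphism from $N$ to $(B\rtimes\langle\omega\rangle)\times\widehat H$. The Holonomy Equality splits accordingly. Its second component is the equation defining $\cY$. If $\tau_{j1},\dots,\tau_{jq}$ are the real coordinates of $u_j$, its first component is
$$\sum_{j=1}^{4g-4}\Ad(\omega)^{j-1}\sum_{i=1}^q\tau_{ji}h_i'=0 .$$
Hence $\cZ=W\times\cY$, where $W$ is the vector space of solutions of this equation, together with the logarithms of the $B$--components of the $A_i$ and $B_i$. The group $H$ acts only on $\cY$. The group $B$ acts only on $W$, freely and by translations. Since the $h_i'$ span $\fb$,
$$\dim W/B=2g\dim\fb+(4g-4)q-2\dim\fb=(2g-2)\dim\fg_\Theta .$$

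The group $B$ acts on $\fu_\alpha$ by scalars. So, for $z=(\zeta,y)\in W\times\cY$, the bundle $E(\fu_\alpha)$ is the tensor product of a flat line bundle depending on $\zeta$ and of a flat bundle depending on $y$. The logarithmic holonomy of the line bundle is a class in $H^1(\widehat S_0;\R)$ which is linear in $\zeta$, and its length is obtained by integrating a closed form representing this class along the flow. Therefore
\begin{equation}
\label{eq:Lengths}
\Lambda_\alpha(\nu)=\Lambda'_{\alpha,\nu}(\zeta)+\Lambda''_{\alpha,\nu}(y),
\end{equation}
where $\Lambda'_{\alpha,\nu}$ is a linear form on $W/B$.

For a homomorphism $\chi\colon\Gamma\to C$, let $y_\chi\in\cY$ be the point with $A_i=\chi(a_i)$, $B_i=\chi(b_i)$ and all $y_j=o$. The product $\rho_0\chi$ is a positive representation, with the same flag curve and slithering maps as $\rho_0$. These maps are in $\PSL_2(\R)$. So its shear invariant is $\eta_0\chi$, where the shear invariant $\eta_0$ of $\rho_0$ is valued in $\exp(\R h)\langle\omega\rangle$. Its triangle invariants are those of $\rho_0$, and are fixed by $C$. Consequently
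\begin{equation}
\label{eq:Compact}
\Phi(\rho_0\chi)=(\zeta_0,y_\chi)
\end{equation}
for some $\zeta_0\in W$. Taking $\chi$ trivial shows that all $\Lambda'_{\alpha,\nu}(\zeta_0)$ are positive.

\begin{proof}[Proof of Theorem~\ref{thm:Split}]
Here $\cY$ is a point and $\fg_\Theta=\fg$. By \eqref{eq:Lengths}, $\cZ_\lambda/L$ is an open convex polyhedral cone in $W/B$, and it contains the image of $\rho_0$. In particular $\Pos_G(S)$ is connected. It is open and closed in $\Hom(\Gamma,G)/G$, because this holds for the $\Theta$--positive representations \cite{GLW, BGLPW} and because the component containing the image of a triple under the limit map is locally constant. So it is the Hitchin component. This component is an analytic manifold over which normalized representatives can locally be chosen analytically, and Theorem~\ref{thm:Phi} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Model}]
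We have $\cZ/L=(W/B)\times(\cY/H)$. This space is metrizable, since $H$ acts properly on $Y$ and hence on $\cY$. Write it as $X\times\R$, where $\R$ is the direction of $\zeta_0$. By \eqref{eq:Lengths}, the open subset $O=\cZ_\lambda/L$ meets each line $\{x\}\times\R$ in a half-line $(t_0(x),\infty)$.

A partition of unity provides a continuous function $t_1>t_0$ on $X$. For $(x,t)\in O$, let $\delta(x,t)$ be the minimum of $1$ and of the distance to the complement of $O$, for a product metric. Then
$$(x,t)\longmapsto\Bigl(x,\ \int_{t_1(x)}^t\frac{ds}{\delta(x,s)}\Bigr)$$
is a homeomorphism $O\to X\times\R$, because $\delta(x,s)\leq\min\{1,s-t_0(x)\}$ makes the integral diverge at both ends. Note that it commutes with the projection to $\cY/H$.
\end{proof}

\section{Global topology for the exceptional groups}
\label{sect:Global}

We now prove Theorem~\ref{thm:Components}. For the five groups in its statement, $c_\beta$ is the cone of positive definite Hermitian $3\times3$ matrices over a real division algebra \cite{GW}. The relevant data are as follows.
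$$
\begin{array}{c|ccccc}
G & F_{4(4)} & E_{6(2)} & E_{7(-5)} & E_{8(-24)} & E_{7(-25)}\\ \hline
\kappa & 3&3&3&3&1\\
\fs & \mathfrak{sl}_3(\R)&\mathfrak{sl}_3(\C)&\mathfrak{sl}_3(\mathbb H)&\mathfrak e_{6(-26)}&\mathfrak e_{6(-26)}\\
C & \mathrm{SO}(3)&\mathrm{PSU}(3)&\mathrm{PSp}(3)&F_4&F_4\\
|\pi_1(C)| & 2&3&2&1&1
\end{array}
$$
Let us justify the line for $C$. The group $L$ acts faithfully on $\bigoplus\fu_\alpha$, so $C$ is an open subgroup of the automorphism group of the Jordan algebra $\fu_\beta$ \cite{FK}. That group is connected, except for the transposition in the complex case. The transposition induces an outer automorphism of $\fs_\C$, and so does not come from the connected group $(L_\Theta)_\C$. In particular, $H$ is connected with trivial center.

A point of $\cY$ is a homomorphism $\varrho$ from the orbifold group
$$\Omega=\bigl\langle a_i,b_i,c_1,\dots,c_n \bigm| \textstyle\prod[a_i,b_i]\prod c_j=1,\ c_j^2=1\bigr\rangle$$
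to $\widehat H$, with $\varrho(a_i),\varrho(b_i)\in H$ and $\varrho(c_j)=\theta_{y_j}$. Let $\widehat\Omega=\varrho^{-1}(H)$, which does not depend on $\varrho$. If $X$ is a Riemann surface homeomorphic to $S$, then $\widehat\Omega$ is the fundamental group of a double cover $\pi\colon\widehat X\to X$ branched over $n$ points. Let $\iota$ be the covering involution, and let $\mathfrak X$ be the Hausdorff space of conjugacy classes of reductive representations $\widehat\Omega\to H$.

\begin{lem}
\label{lem:Restriction}
Restriction to $\widehat\Omega$ defines a closed embedding $\cY/H\to\mathfrak X$.
\end{lem}

\begin{proof}
The group $\varrho(\widehat\Omega)$ is normalized by the Cartan involution $\varrho(c_1)$, so it is reductive.

Suppose that $\varrho$ and $\varrho'$ agree on $\widehat\Omega$. The transvection $\varrho'(c_1)\varrho(c_1)=\exp(2Z)$ then centralizes $\varrho(\widehat\Omega)$, and so does its unique hyperbolic square root $\exp Z$. The latter conjugates $\varrho(c_1)$ to $\varrho'(c_1)$, hence $\varrho$ to $\varrho'$. This proves injectivity.

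Choose a finite generating set of $\widehat\Omega$ which is invariant under conjugation by $c_1$. The sum of the displacement functions of its images is convex on $Y$ and invariant under $\theta_{y_1}$, so it is minimal at $y_1$. If the restrictions of a sequence $\varrho_k$ converge in $\mathfrak X$, these minima are bounded. After conjugating so that $y_1=o$, the sequence $\varrho_k$ is therefore bounded. So the map is proper.
\end{proof}

Let $\fm$ be the complexification of the $(-1)$--eigenspace of $\theta$ in $\fs$. A \emph{Higgs bundle} on $\widehat X$ is a holomorphic principal $C_\C$--bundle $\widehat E$ together with a holomorphic section of $\widehat E(\fm)\otimes K_{\widehat X}$. The non-abelian Hodge correspondence is a homeomorphism between $\mathfrak X$ and the moduli space of polystable Higgs bundles \cite{Cor, GGM}.

Let $\cM$ be the $\iota$--anti-invariant part of $\pi_*K_{\widehat X}$. It is a line bundle on $X$ of degree $2g-2+n/2$, and $\pi^*\cM=K_{\widehat X}$. A \emph{pair} $(E,\phi)$ consists of a $C_\C$--bundle $E$ on $X$ and of $\phi\in H^0(E(\fm)\otimes\cM)$. It pulls back to a Higgs bundle on $\widehat X$, whose Higgs field is anti-invariant under $\iota$.

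\begin{lem}
\label{lem:Pairs}
Every point of $\cY/H$ corresponds to the pullback of a pair. Conversely, every pair with stable pullback comes from $\cY/H$. This applies in particular when $E$ is stable, and $(E,0)$ then comes from a point $y_\chi$.
\end{lem}

\begin{proof}
Given $\varrho$, there is an $\widehat\Omega$--equivariant harmonic map $f$ from the universal cover of $\widehat X$ to $Y$ \cite{Cor}. The map $\varrho(c_1)\circ f\circ c_1$ is another one. Their midpoint is harmonic by convexity of the energy, and it is $\Omega$--equivariant. The Higgs bundle is obtained by pulling back the $C$--bundle $H\to Y$ by this map. Let $\gamma\in\Omega-\widehat\Omega$ act on the total space $H$ by $k\mapsto\varrho(\gamma)k\theta$. This lifts $\iota$ to the bundle, preserves its connection, and changes the sign of the Higgs field. The fixed point of $c_j$ is sent to $y_j$, and $c_j$ acts trivially on the fiber over $y_j$. So the Higgs bundle descends to a pair on $X$.

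Conversely, if the pullback of a pair is stable, its solution of the Hitchin equation is unique and therefore $\iota$--invariant. The composition of $\iota$ with $\theta$ then preserves the associated flat $H$--bundle. This extends the holonomy to $\Omega\to\widehat H$. Each $c_j$ is sent to a Cartan involution $\theta_{y_j}$, because $\iota$ acts trivially on the fibers of $\pi^*E$ at the branch points.

If $E$ is stable, it comes from an irreducible representation $\chi\colon\Gamma\to C$ \cite{Ram}. Since $\widehat\Omega\to\Gamma$ is onto, $\pi^*E$ is stable, and so is any Higgs bundle with this underlying bundle.
\end{proof}

The next step is a dimension count, of the kind used in \cite{BeDr} to show that the stack of bundles is ``very good''. When $C=\mathrm{SO}(3)$, we view $E$ as an orthogonal vector bundle of rank $3$. If it is unstable, it has a canonical isotropic line subbundle $D$ of degree $d>0$. Call the pair \emph{extremal} if $\phi$ induces an isomorphism $D\to(D^\perp/D)\otimes\cM$.

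\begin{lem}
\label{lem:Density}
A pair with polystable pullback is a limit of pairs whose bundle is stable, unless $C=\mathrm{SO}(3)$ and the pair is extremal.
\end{lem}

\begin{proof}
Place $E$ in a versal family of bundles with smooth base $\cT$, and let $\chi_0$ be the Euler characteristic of $E(\fm)\otimes\cM$. The variety of pairs over $\cT$ is locally the kernel of a map between vector bundles whose ranks differ by $\chi_0$. So an irreducible component $\mathcal C$ containing our pair has dimension at least $\dim\cT+\chi_0$. Over a given bundle, the pairs form a vector space of dimension $\chi_0+h^1$, where
$$h^1=h^0\bigl(E(\fm)\otimes K_X\cM^{-1}\bigr),\qquad \deg K_X\cM^{-1}=-n/2<0 .$$
Over the semistable locus $h^1=0$, the pairs form a vector bundle, and those with stable $E$ are dense. So we are done if the generic bundle of $\mathcal C$ is semistable. Suppose that it is not.

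Its Harder--Narasimhan reduction filters the adjoint bundle and $E(\fm)$, with semistable quotients. Let $\mathcal E_j$ and $\mathcal F_j$ be their respective quotients of positive slope. The corresponding stratum of $\cT$ has codimension
$$c=\sum_j\bigl(\deg\mathcal E_j+(g-1)\rk\mathcal E_j\bigr)>\sum_j\deg\mathcal E_j$$
by \cite[\S10]{AB}. A semistable bundle has no section if its slope is negative, and has $h^0\leq\deg+\rk$ otherwise. Hence $h^1\leq\sum\deg\mathcal F_j$.

Assume first that $C\neq\mathrm{SO}(3)$. Then $\fm$ is the adjoint representation of $\mathrm{PSU}(3)$, or the representation of dimension $14$ of $\mathrm{PSp}(3)$, or that of dimension $26$ of $F_4$. Its non-zero weights are roots of $C$ (the short ones in the last two cases), and have multiplicity $1$. Now $\sum\deg\mathcal F_j$ and $\sum\deg\mathcal E_j$ are the sums of the positive values taken on the Harder--Narasimhan type by the weights of $\fm$ and by the roots, respectively. So $h^1<c$, and $\dim\mathcal C<\dim\cT+\chi_0$. This is a contradiction.

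Now assume that $C=\mathrm{SO}(3)$, so that $\deg\cM=8(g-1)$ and $c=d+g-1$. The bundle $E(\fm)$ of traceless symmetric endomorphisms is filtered with quotients $D^j$, $-2\leq j\leq2$. A generic pair of $\mathcal C$ has semistable pullback, so that $\phi$ does not preserve $D$. There are two cases.

If the component of $\phi$ in $H^0(D^{-2}\cM)$ is non-zero, then $d\leq4(g-1)$. Only $j=2$ contributes to $h^1$, and $h^1\leq\max\{0,2d-6(g-1)+1\}<c$. We reach the same contradiction.

Otherwise $\phi$ has a non-zero component in $H^0(D^{-1}\cM)$, and $d\leq\deg\cM$. The map from the stratum to $\mathrm{Pic}^d(X)$ defined by $D$ is a submersion, by versality. Line bundles $D$ together with a non-zero section of $D^{-1}\cM$ depend on $\deg\cM-d+1$ parameters. For $j\geq0$, the bundle $D^j\cM$ has $h^0=\deg\cM+jd+1-g$. Therefore
\begin{align*}
\dim\mathcal C&\leq(\dim\cT-c)-g+(\deg\cM-d+1)+\sum_{j=0}^2(\deg\cM+jd+1-g)\\
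&=\dim\cT+\chi_0+d-\deg\cM .
\end{align*}
This forces $d=\deg\cM$. By semicontinuity, the original pair has $d\geq\deg\cM$. As it also falls into one of the two cases above, it is extremal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Components}]
By Theorem~\ref{thm:Model} and its proof, $\Pos_G(S)\to\cY/H$ induces a bijection on components. The space $\cY$ is semi-algebraic, so it has finitely many components and they are open, closed and path connected.

If $E$ is stable, the path $(E,t\phi)$ and Lemmas~\ref{lem:Restriction} and~\ref{lem:Pairs} connect the point of $\cY/H$ defined by $(E,\phi)$ to some $y_\chi$. By Lemma~\ref{lem:Density}, every component therefore contains a point $y_\chi$ or a point defined by an extremal pair.

The components of $\Hom(\Gamma,C)$ are in bijection with $\pi_1(C)$, through the usual obstruction class \cite{Ram, AB}. This class extends to a continuous function $\cY\to\pi_1(H)=\pi_1(C)$. To define it, write $\theta_{y_j}=\exp(Z_j)\theta$ with $\theta(Z_j)=-Z_j$, and evaluate the left-hand side of the equation of $\cY$ in the universal cover of $H$. So the points $y_\chi$ occupy exactly $|\pi_1(C)|$ components.

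For an extremal pair, $(E,t\phi)$ converges as $t\to0$, after a diagonal gauge transformation, to the graded pair on $\cM\oplus\mathcal O\oplus\cM^{-1}$. The pullback of this pair is the stable Higgs bundle of the Fuchsian representation $\widehat\Omega\to\mathrm{SL}_3(\R)$ which uniformizes $\widehat X$ \cite{Hit}. Stability is open and invariant under scaling, so the whole path comes from $\cY/H$. The extremal pairs thus lie in a single component. It maps to the Hitchin component of $\widehat X$, and consequently contains no $y_\chi$.

Hence $\Pos_G(S)$ has $3$, $3$, $2$, $1$, $1$ components for the five groups of the table. For $E_{7(-25)}$, the positive representations are the maximal representations whose Toledo invariant has a given sign \cite{BIW, GW}, and we are done.

In the exceptional family $\fg_\Theta$ has type $G_2$. Its Cartan matrix is unimodular, so every sign change is a product of elements $w_\alpha^2\in G$. By Proposition~\ref{prop:FlagCurve}, all $\Theta$--positive representations are then positive, which gives the count. By \cite[Theorems~A and~E]{BCGGO}, the Cayley components form an open and closed set which contains every $\rho_0\chi$. They consist of $\Theta$--positive representations \cite{BCGGO, BGLPW}. For $E_{6(2)}$, $E_{7(-5)}$ and $E_{8(-24)}$, every component of $\Pos_G(S)$ contains some $\rho_0\chi$ by \eqref{eq:Compact}, and so is a Cayley component. For $F_{4(4)}$ there are three Cayley components \cite[\S7]{BCGGO}, and these must be the three components of $\Pos_G(S)$.
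\end{proof}

\end{document}
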